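\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Random Field Induced Order in the Quantum Heisenberg Ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a quenched random field can order a quantum spin system with a continuous symmetry. In every dimension $d\ge2$ and for every spin, including spin $1/2$, the nearest neighbor Heisenberg ferromagnet in an arbitrarily weak planar random field has long range order at low positive temperature. The order is perpendicular to the plane of the field and nearly saturated. In two dimensions it is due entirely to the disorder, since the pure model obeys the Mermin--Wagner theorem. The same holds for weakly easy-plane ferromagnets in a uniaxial random field of suitable strength. The proof combines the Lee--Yang theorem with homogenization and a Peierls estimate. It needs neither reflection positivity nor a positive path integral.
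\end{abstract}

\noindent
\textit{Introduction.}
Two classical results restrict ordering in low dimension. Thermal fluctuations prevent the breaking of a continuous symmetry in two dimensions \cite{MW}, and a random field conjugate to the order parameter prevents it in up to four \cite{IM,AW,AGL}. Yet a random field confined to a subspace of spin space can produce order in the complementary directions. This effect is known as random field induced order (RFIO). For classical spins it was predicted in \cite{Ah,MP}. A rigorous treatment was announced by Crawford \cite{C1}, and carried out for the XY model by Crawford in three dimensions \cite{C2} and by Crawford and Ruszel in two \cite{CR}.

The systems for which RFIO has been proposed, ultracold gases \cite{Wehr} and quantum Hall ferromagnets \cite{ALL}, are quantum mechanical and carry a pseudo-spin $1/2$. It is suggested in \cite{Wehr,C1} that the effect survives quantum fluctuations. There is support for this from mean field theory \cite{Bera} and from numerics on chains \cite{Nied}, and there is a theorem for a staggered, non-random field \cite{ALSSY}. We know of no published proof for quantum spins in a random field. Here we give one, for the model to which the Mermin--Wagner theorem was first applied.

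Let $\Lambda=(\Z/N\Z)^d$ with $d\ge2$. At each site put a spin $S\in\{\frac12,1,\dots\}$, and let $\sigma_x=(\sigma_x^1,\sigma_x^2,\sigma_x^3)$ be the spin operators divided by $S$. Superscripts on vectors denote components. With $E_{xy}=1-\sigma_x\cdot\sigma_y\ge0$, the Hamiltonian is
\begin{equation}\label{E:H}
H=\sum_{\av{xy}}\big(E_{xy}+\kappa\,\sigma_x^2\sigma_y^2\big)-\sum_x(\epsilon\alpha_x+u)\cdot\sigma_x .
\end{equation}
The $\alpha_x$ are independent and identically distributed in the plane $\R^2\times\{0\}$. They have mean zero and $2\times2$ covariance matrix $\mathsf C$, and $\E\, e^{c|\alpha_x|^2}<\infty$ for some $c>0$. The Heisenberg ferromagnet is the case $\kappa=0$. For $\kappa>0$ the spins prefer the plane of $\ee_1$ and $\ee_3$. The vector $u\in\R^3$ is a symmetry breaking field. We write $\av\cdot$ for the Gibbs state at inverse temperature $\beta$ and $\E$ for the disorder average. When $u=0$, each realization of $H$ has an antiunitary symmetry which reverses $\sigma^3$ and fixes $\sigma^1,\sigma^2$. We show that this symmetry is spontaneously broken.

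Three related models indicate what has to be overcome.

\smallskip\noindent
\textit{The Pure Ferromagnet.}
If $\epsilon=0$, $u=0$ and $d=2$, there is no long range order in $\sigma^3$ at any positive temperature \cite{MW}. The Heisenberg ferromagnet is out of reach of reflection positivity, and a proof of its magnetization in $d\ge3$ has appeared only very recently \cite{OAI}. We do not use that work.

\smallskip\noindent
\textit{The Easy-Axis Ferromagnet.}
Kennedy \cite{Ke} proved that any Ising anisotropy orders the spin $1/2$ ferromagnet in $d\ge2$. There, as in quantum Pirogov--Sinai theory \cite{BKU,DFF}, one expands around known product ground states. In \eqref{E:H} the easy axis appears only at second order in $\epsilon$, and only after averaging over a long distance. The ground states are not known, and a planar field puts complex phases into the usual path integral.

\smallskip\noindent
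\textit{The Classical Random Field Model.}
In \cite{C1,C2,CR} the anisotropy is exposed by subtracting from the angles a multiple of a regularized version of $\epsilon(-\Delta)^{-1}\alpha$. This identifies the basic length $\epsilon_d^{-1}$, where
\[
\epsilon_2=\epsilon\sqrt{|\log\epsilon|},\qquad \epsilon_d=\epsilon\quad(d\ge3).
\]
We borrow this length and this auxiliary field. The classical proofs go on to remove a contour by reflecting its interior and repairing the seam. The repair must cost much less than the surface tension, which is of order $\epsilon_d$. That is hard to arrange when the two sides are entangled. We avoid the reflection altogether by using the Lee--Yang theorem.

\medskip\noindent
\textit{Main Results.}
Throughout, $N$ runs through the powers of two.

\begin{thm}\label{T:1}
Let $d\ge2$ and $\kappa=0$, and suppose that $\mathsf C$ is invertible. For every $\delta\in(0,1)$ there are $\epsilon_0,u_0>0$ with the following property. Let $0<\epsilon<\epsilon_0$, let $S$ be any spin, and let
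\begin{equation}\label{E:beta}
\beta\ge S\,\epsilon^{-4/(d+2)}|\log\epsilon|^2,\qquad |u|\le u_0\epsilon_d^2,\qquad u^3\ge0 .
\end{equation}
Then for all large $N$,
\begin{equation}\label{E:LRO}
\E\av{\sigma_x^3\sigma_y^3}\ge1-\delta\qquad\text{for all }x,y\in\Lambda .
\end{equation}
If moreover $u^3>0$, then
\begin{equation}\label{E:mag}
\liminf_{N\to\infty}\E\av{\sigma_0^3}\ge1-\delta .
\end{equation}
\end{thm}

\noindent
With $u=0$, \eqref{E:LRO} is long range order. Letting $u\to0$ in \eqref{E:mag} gives a spontaneous magnetization along $\ee_3$, for every direction of the symmetry breaking field with $u^3>0$. The bounds are uniform as $\beta\to\infty$, so they hold in the ground state as well. In two dimensions the order persists up to temperatures $\epsilon/(S|\log\epsilon|^2)$. For fixed $S$ this is far above the range, $\epsilon^2$ up to logarithms, obtained for classical spins in \cite{C1,CR}.

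The second result concerns the quantum counterpart of the XY model in a uniaxial field.

\begin{thm}\label{T:2}
Let $d\ge2$ and $K\ge1$, and suppose that $\alpha_x$ is parallel to $\ee_1$ with nonzero variance. Then the conclusions of Theorem \ref{T:1} hold for $K^{-1}\epsilon_d^2\le\kappa\le K\epsilon_d^2$, with $\epsilon_0$ and $u_0$ depending also on $K$.
\end{thm}

\noindent
Thus for each small easy-plane anisotropy there is an interval of field strengths which orders the system. For $S=1/2$ this model describes hard-core bosons with a nearest neighbor attraction, coupled with random amplitudes to an external condensate, in the spirit of \cite{Wehr}.

\medskip\noindent
\textit{Extensions.}
Since $u$ may have a planar part, both theorems cover biased random fields whose mean is a small multiple of $\epsilon_d^2$. Three cases are not covered: chains; anisotropies $\kappa$ of order one, such as the spin $1/2$ XY model; and a uniaxial field with $\kappa=0$, which leaves a continuous symmetry and is the situation of \cite{ALL}.

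\medskip\noindent
\textit{Proofs.}
We prove the two theorems together. The plan is to bound the probability of a contour by the change in free energy under a small local perturbation. The Lee--Yang theorem lets us add a weak field along $\ee_3$ to that perturbation. In the resulting state the magnetization is close to a unit vector in the upper hemisphere. It approximately solves an elliptic equation, whose solutions in that hemisphere stay near the pole.

Constants $C,c$ depend only on $d$, $K$ and the law of $\alpha_x$. We always assume \eqref{E:beta}, take $\epsilon$ small and then $N$ large. No smallness condition on $\epsilon$ depends on $S$, $\beta$ or $N$. Let $L$ be the power of $4$ with $\epsilon_d^{-1}\le L<4\epsilon_d^{-1}$, and tile $\Lambda$ by \emph{cubes} $Q$ of side $L$. Lattice distances are in the supremum norm, and distances between cubes are in units of $L$. For a cube or a set of cubes $\Gamma$, let $\Gamma^{(k)}$ be the union of the cubes within distance $k$ of it. For $A\subset\Lambda$ put
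\[
M_A=\frac1{|A|}\sum_{x\in A}\sigma_x,\qquad \EE_A=\sum_{\av{xy}\subset A}E_{xy}.
\]
In any state we write $m_x=\av{\sigma_x}=(m_x^\perp,m_x^3)$. A Hamiltonian is \emph{admissible} if it has the form
\[
H'=\sum_{\av{xy}}\big(J_{xy}E_{xy}+\kappa\,\sigma_x^2\sigma_y^2\big)-\sum_x(\epsilon\alpha_x+f_x+b_x\ee_3)\cdot\sigma_x
\]
with $\frac12\le J_{xy}\le1$, $f_x\perp\ee_3$, $|f_x|\le L^{-2}$ and $0\le b_x\le L^{-2}$.

\smallskip\noindent
\textbf{Inequalities for Two Spins.}
Realize each spin as the symmetric subspace of $2S$ qubits, so that $\sigma_x$ is the average of their Pauli vectors. Expectations which are affine in $\sigma_x$ and in $\sigma_y$, $x\ne y$, can then be computed from the Pauli vectors $\tau,\tau'$ of one chosen qubit at each site. Let $T_{xy}$ exchange these two qubits and let $\Psi$ be a purification of the state. Since $\tau\cdot\tau'=2T_{xy}-1$, we have $\av{E_{xy}}=\|\Psi-T_{xy}\Psi\|^2$.

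Along a path of length $r$ from $x$ to $y$, $T_{xy}$ is a product of nearest neighbor exchanges in which each bond occurs at most twice. Hence $E_{xy}$ is at most $4r$ times the energy of the path. Summing over the translates of one shortest path from $0$ to $z\neq0$ gives
\begin{equation}\label{E:path}
\sum_{y\in A}E_{y,y+z}\le4|z|_1^2\,\EE_{A'}
\end{equation}
whenever $A'$ contains the translates starting in $A$. Since $\sigma_x\cdot\sigma_x\ge1$, it follows that for equal or adjacent blocks $B,B'$ of side $w$,
\begin{equation}\label{E:poinc}
1-M_B\cdot M_{B'}\le Cw^{2-d}\,\EE_{B\cup B'} .
\end{equation}

\begin{lem}\label{L:two}
In any state, for $x\ne y$, put $j_{xy}=\av{\sigma_x\times\sigma_y}$ and $\varrho_{xy}=(1-|m_x|^2+\av{E_{xy}})^{1/2}$. Then $|m_y-m_x|\le2\av{E_{xy}}^{1/2}$, $|j_{xy}|\le C\av{E_{xy}}^{1/2}$, $|\av{\sigma_x^i\sigma_y^k}-m_x^im_x^k|\le C\varrho_{xy}$, and
\begin{equation}\label{E:const}
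|j_{xy}-m_x\times(m_y-m_x)|+|m_y-m_x-j_{xy}\times m_x|\le C\av{E_{xy}}^{1/2}\varrho_{xy}.
\end{equation}
\end{lem}

\begin{proof}
Write $T=T_{xy}$. If $O$ is self-adjoint and $TOT=-O$, then $2\av O=(\Psi,O\Psi)-(T\Psi,OT\Psi)$, so
\begin{equation}\label{E:odd}
|\av O|\le\av{E_{xy}}^{1/2}\|O\Psi\| .
\end{equation}
This gives the first two bounds. Let $n$ be a unit vector with $m_x=|m_x|n$, and let $\Pi$ project onto the state in which both qubits point along $n$. The projections $P=(1-\tau\cdot n)/2$ and $P'=TPT$ satisfy $\|P'\Psi\|\le\|P\Psi\|+\|\Psi-T\Psi\|$. Thus $\|(1-\Pi)\Psi\|\le C\varrho_{xy}$, which gives the third bound. The components of
\[
(\tau-n)\times(\tau'-n)\qquad\text{and}\qquad \tau'(1-\tau\cdot n)-\tau(1-\tau'\cdot n)
\]
are odd under $T$ and vanish on the range of $\Pi$. For the first operator this holds because $(\tau-n)|n\rangle=\zeta|{-n}\rangle$ for some $\zeta\in\mathbb C^3$, and $\zeta\times\zeta=0$. The two expectations are $j_{xy}-n\times(m_y-m_x)$ and $m_y-m_x-j_{xy}\times n$. Apply \eqref{E:odd}, and then replace $n$ by $m_x$ at a cost $C(1-|m_x|)\av{E_{xy}}^{1/2}$.
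\end{proof}

\noindent
\textbf{Consequences of the Lee--Yang Theorem.}
The zero-free region used next is due to Asano, Suzuki--Fisher and Dunlop \cite{As,SF,Du}. It is unaffected by real transverse fields, whatever their directions. We include the short proof.

\begin{lem}\label{L:LY}
In the Gibbs state of an admissible Hamiltonian, $m_x^3\ge0$ for all $x$. If $b_x\ge b>0$ on $B\subset\Lambda$, then for $i=1,2,3$,
\[
\Var(M_B^i)\le\frac{4}{\beta b|B|}+\frac{C}{\sqrt b\,|B|}\Big(1+\frac1{|B|}\sum_{x\in B}|\alpha_x|\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
To an operator $O$ on the qubits associate the polynomial $\sum_{s,s'}O_{ss'}z^sw^{s'}$, where $s_j=0$ for $\tau_j^3=1$ and $s_j=1$ otherwise. Call a family $O(t)$, holomorphic in $|t|<b$, \emph{stable} if this polynomial has no zeros with $|t|<b$ and all $|z_j|,|w_j|<1$.

If $a_0+a_1z+a_2w+a_3zw\ne0$ for $|z|,|w|<1$, then setting $z=w$ shows that $a_0\neq0$ and $|a_3|\le|a_0|$. By the maximum principle for $a_3/a_0$, the contraction $a_0+a_3$ is either zero-free or identically zero in the remaining variables. So products and partial traces of stable families are stable unless they vanish identically. By Hurwitz's theorem the same is true of locally uniform limits.

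For $k\in\mathbb C^3$ with $\re k^3\ge|\im k^\perp|$, the form $|v_0|^2-|v_1|^2$ is nondecreasing along $\dot v=(k\cdot\tau)v$. Hence $e^{sk\cdot\tau}$ is stable for $s\ge0$. Up to a constant, minus the interaction of two qubits is a nonnegative combination of $\tau^1\tau'^1\pm\tau^2\tau'^2+\tau^3\tau'^3$. For the upper sign, the exponential has polynomial proportional to
\[
(1+z_1w_1)(1+z_2w_2)+c\,(1+z_1w_2)(1+z_2w_1),\qquad c\ge0,
\]
and for the lower sign $z_2$ and $w_2$ are interchanged. This has no zeros, because $z\mapsto(1+zw_1)/(1+zw_2)$ maps the unit disc onto a convex set avoiding $0$. The projection onto the symmetric subspaces is a limit of products of such exponentials. By Trotter's formula, $\exp(-\beta H'+\beta t\sum_{x\in B}\sigma_x^i)$ times this projection is stable. Its partial traces are nonzero at $t=0$, so they are stable too.

Take $B$ empty and trace out all but one qubit. Then $|a_3|\le|a_0|$ says that $m_x^3\ge0$. For general $B$, the full trace $Z(t)$ has no zeros in $|t|<b$, and $|Z(t)|\le e^{\beta b|B|}Z(0)$ there. The Borel--Carath\'eodory inequality gives $(\log Z)''(0)\le4\beta|B|/b$. So the Duhamel two-point function of $O=\sum_{x\in B}(\sigma_x^i-m_x^i)$ satisfies $(O,O)\le4|B|/(\beta b)$. We conclude with the Falk--Bruch inequality (see \cite{DLS}) in the form
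\[
\av{O^2}\le(O,O)+\tfrac12\big(\beta\,(O,O)\,\av{[O,[H',O]]}\big)^{1/2},
\]
since $\|[O,[H',O]]\|\le C\sum_{x\in B}(1+|\alpha_x|)$.
\end{proof}

\noindent
\textbf{A Local Energy Bound.}
Let $(\omega_k,\phi_k)$ be the nonzero eigenvalues and the normalized eigenvectors of the Neumann Laplacian on a cube $Q$. Put $\|\alpha\|_Q^2=\sum_k\omega_k^{-1}|\sum_x\phi_k(x)\alpha_x|^2$ and
\[
D_Q=1+L^{-d}\sum_{x\in Q}|\alpha_x|+L^{2-d}\Big(\epsilon\Big|\sum_{x\in Q}\alpha_x\Big|+\epsilon^2\|\alpha\|_Q^2\Big).
\]
These variables are independent. The choice of $L$ gives $\epsilon^2L^{2-d}\sum_k\omega_k^{-1}\le C$ and $\epsilon L^{2-d/2}\le C$. Normalized linear forms in $\alpha$ are uniformly sub-Gaussian, so by Jensen's inequality
\begin{equation}\label{E:expD}
\E\, e^{cD_Q}\le C .
\end{equation}
By the first bound of Lemma \ref{L:two}, in any state
\begin{equation}\label{E:field}
\epsilon\Big|\sum_{x\in Q}\alpha_x\cdot m_x\Big|\le4L^{d-2}D_Q+\tfrac14\av{\EE_Q}.
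\end{equation}

We also need an entropy bound, for which we follow \cite{CGS}. Let $B$ be a block whose side $w$ is the least power of two with $w\geq L^{2/(d+2)}$. On the subspace of total spin $S|B|-k$ we have $\sum_{x\ne y\in B}E_{xy}\ge k|B|/S$, and hence $\EE_B\ge ck/(Sw^2)$ by \eqref{E:path}. This subspace has dimension at most $(2S|B|+1)|B|^k$. As \eqref{E:beta} implies $\beta\ge cSw^2|\log\epsilon|^2$, we get $\Tr_B e^{-\beta\EE_B/8}\le2(2S|B|+1)$. By the Gibbs variational principle and subadditivity, the entropy $\mathsf S_A$ of any state restricted to a union $A$ of cubes therefore satisfies
\begin{equation}\label{E:ent}
\beta^{-1}\mathsf S_A\le\tfrac18\av{\EE_A}+CL^{-2}|A| .
\end{equation}

\begin{lem}\label{L:energy}
There is a constant $\theta\in(0,1)$ such that, with $X_Q=\sum_{Q'}\theta^{\dist(Q,Q')}D_{Q'}$, the Gibbs state $\rho$ of every admissible Hamiltonian satisfies
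\[
\av{\EE_{Q^{(R)}}}\le C\theta^{-R}L^{d-2}X_Q\qquad\text{for all $Q$ and }R\ge0 .
\]
\end{lem}

\begin{proof}
Put $A=Q^{(k)}$, $A'=Q^{(k+1)}$ and $W=\av{\EE_{A'}-\EE_A}+L^{-2}|A'|$. We first build a state $\rho'$ with $\av{\EE_{A'}}_{\rho'}\le CW$ which agrees with $\rho$ outside $U=\{x:\dist(x,A)\le r\}$. The integer $r\in[L/2,3L/4]$ is chosen below.

At each $y\in U$ pick $i\in\{1,2,3\}$ uniformly, measure $\sigma_y^i$, and let $v_y$ be $3\ee_i$ times the outcome. Write $\mathsf E$ for the average over these measurements, and $\tilde m_z$ for the magnetization at $z\notin U$ given the outcomes. Then $|v_y|\le3$ and
\[
\mathsf E\,v_y\cdot v_z=1-\av{E_{yz}}\quad(z\in U,\ z\ne y),\qquad \mathsf E\,v_y\cdot\tilde m_z=1-\av{E_{yz}}\quad(z\notin U).
\]
Let $\ell=\sqrt L$. For $x\in U$ set $\bar v_x=\sum_{y\in U}h(x,y)v_y$, where $h(x,\cdot)$ is the probability vector on $U$ proportional to $(2\ell-\dist(x,y))_+$. For neighbors $x,x'\in U$, the differences $c_y=h(x,y)-h(x',y)$ sum to zero and are $O(\ell^{-d-1})$. Hence
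\begin{align}
\mathsf E|\bar v_x-\bar v_{x'}|^2&\le\sum_{y\ne z}|c_yc_z|\av{E_{yz}}+C\ell^{-d-2},\label{E:bulk}\\
\mathsf E\big(|\bar v_x-\tilde m_z|^2+1-|\tilde m_z|^2\big)&\le2\sum_yh(x,y)\av{E_{yz}}+C\ell^{-d}\qquad(z\notin U).\label{E:bdry}
\end{align}

To turn these vectors into spins we project from a random center, as in \cite{HKL}. Let $a$ be uniform in the ball of radius $1/2$ in $\R^3$, and let $\Pi_a(v)$ be the point where the ray from $a$ through $v$ meets the unit sphere. Then $\Pi_a$ fixes the sphere, and $|\Pi_a(v)-\Pi_a(v')|\le C|v-v'|/|v-a|$. So the average over $a$ of $|\Pi_a(v)-\Pi_a(v')|^2$ is at most $C|v-v'|^2$. Let $\chi:\Lambda\to[0,1]$ have gradient $O(1/L)$, vanish where $\dist(x,A)\le L/4$, and equal $1$ where $\dist(x,A)\ge L/2$. Replace the spins in $U$ by the coherent states with directions $n_x=\Pi_a(\chi_x\bar v_x)$. Averaging over $a$ and the measurements defines $\rho'$.

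A bond inside $U$ now has energy $\frac12|n_x-n_{x'}|^2$. This vanishes if $\chi=0$ at both ends. Otherwise its mean is at most $CL^{-2}$ plus $C$ times \eqref{E:bulk}. A bond from $x\in U$ to $z\notin U$ has energy
\[
1-n_x\cdot\tilde m_z\le1-|\tilde m_z|+\tfrac12|n_x-\Pi_a(n')|^2,
\]
where $n'$ is a unit vector along $\tilde m_z$. Its mean is at most $C$ times \eqref{E:bdry}. All pairs $y,z$ which occur satisfy $\dist(y,z)\le5\ell$ and $L/8\le\dist(y,A)\le7L/8$. By \eqref{E:path}, the sum of $\av{E_{yz}}$ over such pairs is at most $C\ell^{d+2}W$. As $\ell^{-d-2}\le L^{-2}$, the bonds inside $U$ contribute at most $CW$. A given bond leaves $U$ for at most one value of $r$. So for some $r$ the bonds leaving $U$ contribute at most $CL^{-1}(\ell^2W+\ell^{-d}|A'|)\le CW$. All other bonds are unchanged, and $\av{\EE_{A'}}_{\rho'}\le CW$ follows.

The free energy of $\rho$ is at most that of $\rho'$. The two states agree outside $U$. By subadditivity and the Araki--Lieb inequality, their entropies differ by at most $\mathsf S_{A'}(\rho)+\mathsf S_{A'}(\rho')$. Using \eqref{E:field} and \eqref{E:ent} for both states, we obtain
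\[
\big(\tfrac12-\tfrac14-\tfrac18\big)\av{\EE_{A'}}_\rho\le2\av{\EE_{A'}}_{\rho'}+CL^{d-2}\sum_{Q'\subset A'}D_{Q'} .
\]
Thus $Y_k=\av{\EE_{Q^{(k)}}}$ satisfies $Y_{k+1}\le C_1\big(Y_{k+1}-Y_k+L^{d-2}\sum_{Q'\subset A'}D_{Q'}\big)$ with $C_1>1$. With $\theta=1-1/C_1$, this reads $Y_k\le\theta Y_{k+1}+L^{d-2}\sum_{Q'\subset Q^{(k+1)}}D_{Q'}$. The sequence $Y_k$ is bounded because $\Lambda$ is finite. Iterating from $k=R$, as in Widman's hole-filling argument, proves the lemma.
\end{proof}

\noindent
\textbf{The Effective Equation.}
We first study the limiting equation and then derive it.

\begin{lem}\label{L:pde}
Given $\gamma,\eta>0$, there are an integer $R\ge1$ and $f_0\in(0,1]$ with the following property. Let $\Omega=(-R-\frac12,R+\frac12)^d$, and let $m=(p,q)\in H^1(\Omega;\mathbb S^2)$, with $p\in\R^2$ and $q\ge0$, be a weak solution of
\begin{equation}\label{E:pde}
\dv(m\times\nabla m)+m\times(f+b\ee_3-\mathsf Ap)=0 .
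\end{equation}
Here $\mathsf A\ge\gamma$ is a symmetric $2\times2$ matrix, $f$ is planar with $|f|\le f_0$, and $b$ is bounded with $\inf b>0$. Then the integral of $|p|$ over $[-\frac12,\frac12]^d$ is at most $\eta/2$.
\end{lem}

\begin{proof}
Two components of \eqref{E:pde} read $\dv(q\nabla p-p\nabla q)=q(\mathsf Ap-f)+bp$. Test this against $\psi^2p/(q+t)$, where $t=\inf b/\gamma$ and $\psi$ is Lipschitz with compact support. Using $|m|=1$ we find
\[
\int\psi^2I-2\int\psi\,\frac{\nabla\psi\cdot\nabla q}{q+t}+\int\psi^2\,\frac{q\,p\cdot(\mathsf Ap-f)+b|p|^2}{q+t}=0,
\qquad I=\frac{q|\nabla m|^2}{q+t}+\frac{|\nabla q|^2}{(q+t)^2}.
\]
Since $|\nabla q|\le|p||\nabla m|$, we have $|p|^2I\ge|\nabla q|^2/(q+t)^2$. So the first two terms together are at least $-\int|\nabla\psi|^2|p|^2$. By the choice of $t$,
\[
\int\psi^2\big(\gamma|p|^2-f_0|p|\big)\le\int|\nabla\psi|^2|p|^2 .
\]
Take $\psi=(e^{-\mu|x|}-e^{-\mu R})_+$ with $\mu^2=\gamma/8$. Then $|\nabla\psi|^2\le\frac\gamma4(\psi^2+e^{-2\mu R})$, and we get $\int\psi^2|p|^2\le C_\gamma(f_0^2+R^de^{-2\mu R})$. Choose $R$ large and $f_0$ small.
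\end{proof}

It is essential below that $R$ and $f_0$ do not depend on $\inf b$.

\begin{lem}\label{L:local}
Given $\eta>0$, there are $R$ and $f_0\in(0,1]$ such that the following holds for any $b_0,\zeta\in(0,1)$ and $X_0<\infty$, once $\epsilon$ is small enough. There are events $\mathcal T_Q$ of probability at least $1-\zeta$, determined by the disorder in $Q^{(R)}$, such that if $\mathcal T_Q$ occurs and $X_Q\le X_0$, then
\[
L^{-d}\sum_{x\in Q}|m_x^\perp|\le\eta
\]
in the Gibbs state of every admissible Hamiltonian with $J\equiv1$ that has $|f_x|\le f_0L^{-2}$ and $b_x\ge b_0L^{-2}$ on $Q^{(R)}$.
\end{lem}

\begin{proof}
For the moment let $R\geq1$ be arbitrary. Rescale $Q^{(R)}$ to $\Omega$ and regard lattice functions as step functions. Let $\partial_i^L$ be $L$ times the forward difference in direction $i$, and let $\dv^L$ be $L$ times the backward divergence.

\emph{The disorder.} Let $g=\epsilon(-\Delta+L^{-2})^{-1}\alpha$, with periodic boundary conditions on $Q^{(R)}$, and let $G_i=\partial_i^Lg$. At interior sites,
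\begin{equation}\label{E:corr}
L^2\epsilon\alpha=g-\dv^LG .
\end{equation}
Averaging over the eigenvalues $\omega$ of the periodic operator $-\Delta$, we have
\[
\E\sum_iG_i\otimes G_i=\gamma_\epsilon\mathsf C,\qquad
\gamma_\epsilon=\epsilon^2L^2\operatorname{avg}\frac{\omega}{(\omega+L^{-2})^2},\qquad
\E|g|^2\le C\epsilon^2\operatorname{avg}\frac1{(\omega+L^{-2})^{2}}.
\]
The first average is of order $\log L$ if $d=2$ and of order $1$ otherwise. So $c\le\gamma_\epsilon\le C$, uniformly in $R$. The second average is $O(L^2)$ if $d=2$ and $O(L)$ otherwise, so $\E|g|^2\to0$ as $\epsilon\to0$. Since $g$ and $G$ are linear in $\alpha$, also $\E|g|^4\to0$ and $\E|G|^4\le C$.

Under the hypotheses of either theorem, $\gamma_\epsilon\mathsf C+2d\kappa L^2\ee_2\otimes\ee_2\ge\gamma$ for a constant $\gamma>0$ independent of $R$. Fix $R$ and $f_0$ from Lemma \ref{L:pde}. In the rest of this proof constants may depend on $R,b_0,\zeta,X_0$.

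The map $\alpha\mapsto G$ has operator norm $O(\epsilon L^2)$ and Hilbert--Schmidt norm $O(L^{d/2})$ on $\ell^2$. For $|\varphi|\le1$, the entries of $\int\varphi\sum_iG_i\otimes G_i$ are thus quadratic forms in $\alpha$ with variance $O(\epsilon^2L^{4-d})=o(1)$. By the Arzel\`a--Ascoli theorem,
\[
\Xi=\int|g|^4+\sup_\varphi\Big|\int\varphi\Big(\sum_iG_i\otimes G_i-\gamma_\epsilon\mathsf C\Big)\Big|
\]
tends to zero in probability, where the supremum is over $1$-Lipschitz $\varphi$ with $|\varphi|\le1$. Let $\mathcal T_Q$ be the event that $\Xi\le\xi_\epsilon$ and $\int|G|^4\le C$. It has probability at least $1-\zeta$ if $C$ is large and $\xi_\epsilon\to0$ slowly enough.

\emph{Compactness.} Suppose that the conclusion fails along a sequence $\epsilon\to0$, with any choices of $S,\beta,N,\alpha$ and $H'$. Put $\mathcal J_i(x)=Lj_{x,x+\hat\imath}$, where $\hat\imath$ is the $i$th lattice vector. By Lemmas \ref{L:energy} and \ref{L:two}, the functions $L\av{E_{x,x+\hat\imath}}^{1/2}$, $\partial_i^Lm$ and $\mathcal J_i$ are bounded in $L^2(\Omega)$. Along a subsequence, $m$ converges in every $L^s$, $s<\infty$, to a limit in $H^1$ which we also call $m$, and $\partial_i^Lm\rightharpoonup\partial_im$. We may also assume that $L^2f_x$ and $L^2b_x$ have weak-$*$ limits $f$ and $b$, that $\kappa L^2\to\kappa_0$, and that $\gamma_\epsilon\mathsf C\to\mathsf C_0$.

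Lemma \ref{L:LY} gives $m^3\ge0$. For a block $B$ of side $L/P$, with $P$ a fixed power of two,
\[
\frac1{|B|}\sum_{x\in B}(1-|m_x|^2)\le\av{1-M_B\cdot M_B}+\sum_i\Var(M_B^i).
\]
The variances are $O(\beta^{-1}L^{2-d}+L^{1-d})=o(1)$ by Lemma \ref{L:LY}. By \eqref{E:poinc}, the first term is $O(P^{-2})$ on average over $B$. As $P$ is arbitrary, the limit has $|m|=1$, and the bounded functions $\varrho_{x,x\pm\hat\imath}$ tend to zero in every $L^s$, $s<\infty$. So \eqref{E:const} gives $\mathcal J_i\rightharpoonup m\times\partial_im$.

\emph{The equation.} The identity $\av{[H',\sigma_x]}=0$ reads
\[
\sum_{y\sim x}\big(j_{xy}-\kappa\av{\sigma_y^2\sigma_x}\times\ee_2\big)+m_x\times(\epsilon\alpha_x+f_x+b_x\ee_3)=0 .
\]
By \eqref{E:corr} and the discrete product rule it becomes
\begin{equation}\label{E:eom}
\dv^L(\mathcal J-m\times G)=F-\sum_i(\partial_i^Lm\times G_i)(\cdot-\hat\imath),
\end{equation}
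where $F=\kappa L^2\sum_{y\sim x}\av{\sigma_y^2\sigma_x}\times\ee_2-m_x\times(g_x+L^2f_x+L^2b_x\ee_3)$. The right side of \eqref{E:eom} is bounded in $L^{4/3}$. By Lemma \ref{L:two}, $F\rightharpoonup-m\times(f+b\ee_3-2d\kappa_0(m\cdot\ee_2)\ee_2)$.

To identify the last term of \eqref{E:eom} we use Tartar's method of oscillating test functions. Test \eqref{E:eom} against $\varphi g^a$, with $\varphi\in C_c^\infty(\Omega)$ and $a\in\{1,2\}$. Since $g\to0$ in $L^4$, we get $\int\varphi\sum_iG_i^a(\mathcal J_i-m\times G_i)\to0$. On $\mathcal T_Q$ we have $\sum_iG_i^aG_i\rightharpoonup\mathsf C_0\ee_a$ in $L^2$. Hence $\sum_iG_i^a\mathcal J_i\rightharpoonup m\times\mathsf C_0\ee_a$ in $L^{4/3}$. By \eqref{E:const} and H\"older's inequality with exponents $4,2,4$, the products $G_i^a(\partial_i^Lm-\mathcal J_i\times m)$ tend to zero in $L^1$. Therefore
\[
\sum_iG_i^a\,\partial_i^Lm\rightharpoonup(m\times\mathsf C_0\ee_a)\times m=\mathsf C_0\ee_a-(m\cdot\mathsf C_0\ee_a)\,m .
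\]
Take the cross product with $\ee_a$ and sum over $a$. As $\mathsf C_0$ is symmetric,
\[
\sum_i\partial_i^Lm\times G_i\rightharpoonup-m\times\mathsf C_0m^\perp .
\]
This term is the anisotropy generated by the random field. Finally $G\rightharpoonup0$, because $g\to0$, and so $m\times G\rightharpoonup0$. The limit of \eqref{E:eom} is thus \eqref{E:pde}, with $\mathsf A=\mathsf C_0+2d\kappa_0\ee_2\otimes\ee_2\ge\gamma$ and $b\ge b_0$. Lemma \ref{L:pde} now contradicts the assumed failure of the conclusion.
\end{proof}

\noindent
\textbf{From Free Energies to Probabilities.}
For self-adjoint $V$ put
\[
\Phi(V)=\beta^{-1}\log\big(\Tr e^{-\beta(H-V)}/Z\big),\qquad Z=\Tr e^{-\beta H}.
\]
This function is increasing and convex. In particular
\begin{equation}\label{E:convex}
\Phi(V)\le\av V_{H-V},
\end{equation}
where the subscript indicates the Hamiltonian of the Gibbs state. Fix a set $\Gamma$ of cubes and put $t_*=\log L<\beta$. Call $V$ \emph{slow} if, for some axis $i$, it is a real function of the commuting variables $(\sigma_x^i)_{x\in\Gamma^{(1)}}$ with Lipschitz constant at most $L^{-2}$ in each of them.

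\begin{lem}\label{L:prob}
Let $\mathcal R=Ct_*^2L^{d-4}\sum_{Q\in\Gamma}X_Q$. If $V$ is slow, then $\av{e^{t_*V}}\le e^{t_*(\Phi(V)+\mathcal R)}$. If $V_1,\dots,V_k$ are slow for the same axis, then
\[
\Phi(\max_jV_j)\le\max_j\Phi(V_j)+\mathcal R+t_*^{-1}\log k .
\]
\end{lem}

\begin{proof}
Let $p=\beta/t_*$ and $\NN(O)=Z^{-1/p}\|e^{-t_*H/2}Oe^{-t_*H/2}\|_p$, with the Schatten norm. This is a norm, and it is increasing on positive operators. H\"older's inequality gives $\av O\le\NN(O)$. The Golden--Thompson inequality $\|e^{A+B}\|_p\le\|e^{A/2}e^Be^{A/2}\|_p$ for self-adjoint $A,B$ \cite[\S IX.3]{Bh} gives $e^{t_*\Phi(V)}\le\NN(e^{t_*V})$ for every $V$. Since $e^{t_*\max_jV_j}\le\sum_je^{t_*V_j}$, both claims follow from
\begin{equation}\label{E:N}
\NN(e^{t_*V})\le e^{t_*(\Phi(V)+\mathcal R)}\qquad\text{for slow }V .
\end{equation}

Put $Y(t)=e^{tV}e^{-tH}$ and $H_t=e^{tV}He^{-tV}$. With $s=t_*/(2n)$, the operator $Y(t_*/2)$ is a product of $n$ factors $Y(t+s)Y(t)^{-1}=1+s(V-H_t)+O(s^2)$. Apply H\"older's inequality with exponent $2pn$ to each factor and let $n\to\infty$. This yields
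\[
Z\,\NN(e^{t_*V})^p=\|Y(t_*/2)\|_{2p}^{2p}\le\max_{0\le t\le t_*/2}\Tr e^{\beta(V-\re H_t)},
\]
where $\re H_t=\cosh(t\operatorname{ad}V)H$. Expand each term of $H$ in raising, lowering and diagonal operators for the axis of $V$. Each monomial changes the eigenvalue of $V$ by at most $4L^{-2}$, and leaves it unchanged unless it touches $\Gamma^{(1)}$. Hence
\[
\|\re H_t-H\|\le Ct_*^2L^{-4}\sum_{x\in\Gamma^{(1)}}(1+|\alpha_x|)\le\mathcal R,
\]
which proves \eqref{E:N}.
\end{proof}

\noindent
\textbf{The Peierls Estimate.}
Put $\delta_1=3^{-d}\delta/4$ and $U_Q=1-(M^3_{Q^{(1)}})^2$. Measure all the $\sigma_x^3$, and call $Q$ \emph{bad} if $U_Q>\delta_1$ and \emph{good} otherwise. We claim that for any $\lambda$, if $u_0$ and $\epsilon$ are small, every set $\Gamma$ of $n$ cubes satisfies
\begin{equation}\label{E:peierls}
\E\av{\mathbf 1[\text{all cubes of $\Gamma$ are bad}]}\le3e^{-\lambda n}.
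\end{equation}

We start with an inequality of Modica--Mortola type: $\sigma^3$ cannot change sign without either a large gradient or a planar magnetization. Divide the cubes into blocks $B$ of side $L/P$, with $P$ a power of two. Then $U_Q$ is the average of $1-M_B^3M_{B'}^3$ over all pairs of blocks in $Q^{(1)}$. The function $1-st$ obeys the triangle inequality on $[-1,1]$, as one checks at the endpoints. Join each pair of blocks by a coordinate path, using a path of length two if $B=B'$. This gives
\[
U_Q\le CP^{1-d}\sum_{B\sim B'}(1-M_B^3M_{B'}^3)\le CP^{1-d}\sum_{B\sim B'}\big(1-M_B\cdot M_{B'}+|M_B^1|+|M_B^2|\big),
\]
the sums being over adjacent blocks in $Q^{(1)}$. Let $V=\nu L^{d-2}\sum_{Q\in\Gamma}U_Q$ with $\nu>0$. By \eqref{E:poinc}, $V\le\frac13(V_0+V_1+V_2)$, where
\[
V_0=\frac{C_2\nu}{P}\sum{}^{'}E_{xy},\qquad
V_i=\frac{C_2\nu P}{L^2}\sum_{B\subset\Gamma^{(1)}}\Big|\sum_{x\in B}\sigma_x^i\Big|\quad(i=1,2).
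\]
Here $C_2\ge1$, and the primed sum is over the bonds contained in some $Q^{(1)}$, $Q\in\Gamma$. Consequently $\Phi(V)\le\max_i\Phi(V_i)$.

\emph{Choice of parameters.} The sum $\sum_{Q\subset\Gamma^{(1)}}X_Q$ is a combination of the $D_{Q'}$ with bounded coefficients whose total is at most $Cn$. By \eqref{E:expD} there is $C_\lambda$ such that, with probability at least $1-e^{-\lambda n}$,
\begin{equation}\label{E:ev1}
\sum_{Q\subset\Gamma^{(1)}}X_Q\le C_\lambda n .
\end{equation}
Let $C_3$ be a constant large enough for the two estimates below. Choose, in this order:
\begin{itemize}
\item $P$ with $C_3C_\lambda/P\le\delta_1/4$, and then $\eta$ with $C_3P\eta\le\delta_1/8$;
\item $R$ and $f_0$ from Lemma \ref{L:local}, and then $\nu=f_0/(2C_2P)$ and $u_0=f_0/32$;
\item $b_0=\nu\delta_1(2R+3)^{-d}/8$ and $X_0=C_\lambda/\eta$;
\item $\zeta$ with $2^{3^d}\zeta^{\eta(4R+1)^{-d}}\le e^{-\lambda}$.
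\end{itemize}
The events $\mathcal T_Q$ for cubes at mutual distance more than $2R$ are independent. By the choice of $\zeta$ and a union bound, with probability at least $1-e^{-\lambda n}$,
\begin{equation}\label{E:ev2}
\text{$\mathcal T_Q$ fails for at most $\eta n$ cubes }Q\subset\Gamma^{(1)} .
\end{equation}
Fix a realization of the disorder satisfying \eqref{E:ev1} and \eqref{E:ev2}. Note that $|u|\le f_0L^{-2}/2$.

\emph{The gradient term.} The Hamiltonian $H-V_0$ is admissible. By \eqref{E:convex} and Lemma \ref{L:energy},
\[
\Phi(V_0)\le C_3\nu P^{-1}C_\lambda L^{d-2}n\le\tfrac14\nu\delta_1L^{d-2}n .
\]

\emph{The planar terms.} For $i=1,2$ we have $V_i=\max_sV_{i,s}$, where $s$ assigns a sign to each block and $V_{i,s}=C_2\nu PL^{-2}\sum_Bs_B\sum_{x\in B}\sigma_x^i$ is slow. Let
\[
O=b_0L^{-2}\sum_{x\in\Gamma^{(R+1)}}\sigma_x^3 .
\]
For $0\le t\le1$ the Hamiltonian $H-V_{i,s}-tO$ is admissible. By Lemma \ref{L:LY}, $\Phi(V_{i,s}+tO)$ is nondecreasing in $t$. This step takes the place of reflecting the interior of a contour. With \eqref{E:convex} it gives
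\[
\Phi(V_{i,s})\le\av{V_{i,s}+O}_{H-V_{i,s}-O}.
\]
In this last state, Lemma \ref{L:local} applies to all but $2\eta n$ cubes of $\Gamma^{(1)}$, by \eqref{E:ev1} and \eqref{E:ev2}. On the remaining cubes we use $|m_x^\perp|\le1$. Thus, for every $s$,
\[
\Phi(V_{i,s})\le\big(C_3\nu P\eta+b_0(2R+3)^d\big)L^{d-2}n\le\tfrac14\nu\delta_1L^{d-2}n .
\]

There are at most $2^{(3P)^dn}$ choices of $s$. Both $\mathcal R$ and $t_*^{-1}(3P)^dn$ are $o(L^{d-2})n$ as $\epsilon\to0$. So the second part of Lemma \ref{L:prob} gives $\Phi(V)+\mathcal R\le\frac12\nu\delta_1L^{d-2}n$ for small $\epsilon$. The operator $V$ is slow, and it exceeds $\nu\delta_1L^{d-2}n$ when all cubes of $\Gamma$ are bad. By the first part of Lemma \ref{L:prob}, this event has Gibbs probability at most $\exp(-\frac12t_*\nu\delta_1L^{d-2}n)\le e^{-\lambda n}$. This proves \eqref{E:peierls}.

\begin{proof}[Proof of Theorems \ref{T:1} and \ref{T:2}]
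For a good cube let $s_Q$ be the sign of $M^3_{Q^{(1)}}$. The average of $1-s_Q\sigma_x^3$ over any $L^d$ sites of $Q^{(1)}$ is at most $3^d\delta_1=\delta/4$. In particular, adjacent good cubes have the same sign.

Fix $z\in\Lambda$ and cubes $Q_0,Q_1$ with $Q_0+z\subset Q_1^{(1)}$. Cut the torus of cubes open into a box. Suppose that no nearest neighbor path of good cubes joins $Q_0$ to $Q_1$. Minimal separating sets in a box are $*$-connected, that is, connected when diagonal steps are allowed \cite{Ti}. So some $*$-connected set of bad cubes contains $Q_0$ or $Q_1$, or separates them. If this set has $n$ elements, it comes within distance $n$ of $Q_0$ or $Q_1$, and there are at most $C^n$ such sets. For $\lambda$ large, \eqref{E:peierls} bounds the averaged probability of this situation by $\delta/4$.

Otherwise $Q_0$ and $Q_1$ are good and have the same sign $s$. Since $1-\sigma_x^3\sigma_{x+z}^3\le(1-s\sigma_x^3)+(1-s\sigma_{x+z}^3)$, the average of the left side over $x\in Q_0$ is then at most $\delta/2$. The law of the disorder is translation invariant, so $\E\av{1-\sigma_0^3\sigma_z^3}\le\delta/2+2\cdot\delta/4$. This is \eqref{E:LRO}.

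If $u^3>0$, Lemma \ref{L:LY} with $B=\Lambda$ shows that $0\le\av{M_\Lambda^3}\le1$ and that $\E\Var(M_\Lambda^3)\to0$ as $N\to\infty$. Hence
\[
\E\av{\sigma_0^3}=\E\av{M_\Lambda^3}\ge\E\av{(M_\Lambda^3)^2}-\E\Var(M_\Lambda^3)\ge1-\delta-o(1),
\]
which is \eqref{E:mag}.
\end{proof}

\noindent
\textit{Conclusion.}
An arbitrarily weak planar random field gives the two-dimensional quantum Heisenberg ferromagnet a positive Curie temperature, for every value of the spin, and it selects an ordered phase in all higher dimensions. For this model, and for its weakly easy-plane version, this confirms the expectation of \cite{Wehr,C1} that RFIO occurs in quantum systems.

The mechanism is the classical one: on the scale $\epsilon_d^{-1}$ the random field acts as an anisotropy. Two properties make it accessible for quantum spins. The Lee--Yang theorem holds in arbitrary transverse fields, and every bond of the ferromagnet is minimized by aligned product states. The first property is shared by the spin $1/2$ XY model and the Heisenberg antiferromagnet. Treating those models would require substitutes for Lemmas \ref{L:two} and \ref{L:energy}, which rest on the second.

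\end{document}
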